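# Macroscopic loops in the loop O(n) model on both sides of n = 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the loop O(n) model on the hexagonal lattice has loops at every scale for all $(n,x)$ in an open set containing $\{1\}\times(1/\sqrt3,1]$. In this set we obtain Russo–Seymour–Welsh estimates under arbitrary boundary conditions, polynomial mixing, and uniqueness of the Gibbs measure. In particular, the macroscopic phase predicted by Nienhuis exists for some loop weights $0<n<1$. The proof combines the Beffara–Gayet approach to crossing estimates without positive association with a renormalisation of the non-local loop weight.

## 1. Introduction

Let $\mathbb H$ be the hexagonal lattice, and let $\mathbb T$ be the triangular lattice whose *sites* are the faces of $\mathbb H$. Distances are graph distances in $\mathbb T$. We write $B(z,r)$ for a closed ball, $B_r=B(0,r)$, and $A(r,R)=\{v:r<|v|<R\}$. For $D\subset\mathbb T$, let $\Lambda(D)$ be the set of edges of $\mathbb H$ bordering a face in $D$.

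A *loop configuration* is a subgraph of $\mathbb H$ with all degrees $0$ or $2$. The *support* of a loop is the set of faces bordering it. The diameter of a loop is that of its support. Fix $n,x>0$, a finite edge set $\Lambda$ and a loop configuration $\xi$. The loop O(n) measure on configurations equal to $\xi$ off $\Lambda$ is
$$\mathbb P^\xi_\Lambda(\omega)\propto x^{|\omega\cap\Lambda|}\,n^{\#\{\text{loops of }\omega\text{ meeting a vertex of }\Lambda\}}.$$
A *Gibbs measure* is a measure with these conditional laws.

Nienhuis [N] predicted that for $0<n\le2$ the model has macroscopic loops whenever $x\ge x_c(n)=(2+\sqrt{2-n})^{-1/2}$. The standard quantitative form of this behaviour is the Russo–Seymour–Welsh (RSW) estimate in Theorem 1(a) below.

### Previous results

- For $n=1$ and $x\in[1/\sqrt3,1]$ the model is a ferromagnetic Ising model, and macroscopic loops are known; see [DGPS].
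- Duminil-Copin, Glazman, Peled and Spinka [DGPS] proved RSW and uniqueness for $n\in[1,2]$ and $x=x_c(n)$. They use an FKG inequality valid for $n\ge1$, $nx^2\le1$.
- Glazman–Manolescu [GM] and Glazman–Lammers [GL] treated $n=2$, $x\in[1/\sqrt2,1]$.
- Crawford, Glazman, Harel and Peled [CGHP] proved RSW near $(1,1)$ within the FKG region. They also found long loops for $n=1$, $1<x\le\sqrt3$.
- Glazman, Harel and Zelesko [GHZ] showed, for $(n,x)\in[1,2]\times[1/\sqrt2,1]$, that translation-invariant Gibbs measures have infinitely many loops around each face. They obtain RSW when also $nx^2\le1$.
- Beffara and Gayet [BG] proved RSW for the weakly antiferromagnetic Ising model. They work on the Union Jack lattice and note that the proof adapts to $\mathbb T$, which is the case $n=1$, $1<x<1+\varepsilon$.

All these results have $n\ge1$. Peled and Spinka [PS] list as an open problem the existence of large loops for $0<n<1$ and any $x$. To my knowledge it has not been established at any such parameter.

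### Results

**Theorem 1.** There is an open set $\mathcal U\subset(0,\infty)^2$ containing $\{1\}\times(1/\sqrt3,1]$ such that, for each $(n,x)\in\mathcal U$, the following hold with constants $c,C,\lambda>0$.

(a) For all $R\ge C$, all $\Lambda\supset\Lambda(A(R,2R))$ and all $\xi$,
$$c\le\mathbb P^\xi_\Lambda\big(\text{some loop with support in }A(R,2R)\text{ surrounds }0\big)\le1-c.$$

(b) If $1\le r\le R$ and $\Lambda,\Lambda'\supset\Lambda(B_R)$, then for all $\xi,\xi'$ the restrictions of $\mathbb P^\xi_\Lambda$ and $\mathbb P^{\xi'}_{\Lambda'}$ to $\Lambda(B_r)$ are within $C(r/R)^\lambda$ in total variation.

(c) There is exactly one Gibbs measure. Almost surely it has no infinite path and has infinitely many loops around every face. For $R\ge C$, the expected number of loops surrounding $0$ with support in $B_R$ lies between $c\log R$ and $C\log R$.

We also obtain crossing estimates up to the boundary of rough domains. They concern the spin representation, in which loops are domain walls. Quads and crossings are defined in Section 2.

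**Theorem 2.** For each $(n,x)\in\mathcal U$ there is $c>0$ with the following property. Let $Q$ be a quad with arcs $a,s,b,t$, and let $r\ge1$ be an integer. Suppose that $\operatorname{dist}(a,b)>10r$ and that $a$ splits into $J$ arcs of diameter at most $r$. Then, under every boundary condition and for either sign, there is a crossing of that sign from $s$ to $t$ with probability at least $c^J$.

By compactness, for each $\zeta>0$ the set $\mathcal U$ contains a rectangle $[1-\varepsilon,1+\varepsilon]\times[1/\sqrt3+\zeta,1+\varepsilon]$. Recall that $x_c(1)=1/\sqrt3$. The main new case is $n<1$. Since loops are exponentially short for small $x$ [DPSS], a phase transition follows for $n\in(1-\varepsilon,1)$. The RSW and uniqueness statements are also new in the parts of $\mathcal U$ where $n>1$ and either $nx^2>1$ or $x_c(n)<x<1/\sqrt2$.

The result is perturbative in $n$ and does not give the whole predicted phase diagram. The recent preprint [O] treats a related model below one, the square-lattice random-cluster model with $q<1$ at its self-dual point, using an observable. Our argument uses no observable and covers an open set of parameters.

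### Method

The key idea of [BG] is to replace the FKG inequality by a bound on how much the crossing probability of a *random* quad depends on its boundary condition. That bound comes from crossing estimates at smaller scales, uniform over quads, together with decorrelation.

In [BG], fast decorrelation is a hypothesis. It is unavailable for $n\ne1$, because the loop weight interacts at all scales. We therefore prove mixing and crossing estimates together, in three steps.

1. The Beffara–Gayet induction needs only a small *constant* mixing error at a *fixed* ratio of scales (Section 3).
2. Crossing estimates make the weight of large loops a small local perturbation (Section 4).
3. When only small loops are weighted, an averaged conditional mixing coefficient contracts from one scale to the next (Section 5). This absorbs the perturbation.

Our uniform crossing condition is close to that of [KS], and Lemma 4 is related to the quad-continuity estimate of [SS]. The mixing coefficient is in the spirit of the finite-size criteria of [DS] and the conditional mixing of [RH]. No result of these papers, or of [BG], is assumed.

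## 2. Set-up

Scales are positive integers unless stated otherwise. We write $S^{+\ell}$ for the closed $\ell$-neighbourhood of $S$, and $\|\cdot\|$ for total variation distance. A circuit in an annulus always surrounds its centre.

### Truncated spin models

The domain walls of $\sigma\in\{\pm\}^{\mathbb T}$ form a loop configuration. Whether a given loop is present depends only on the spins in its support. For $h\in\{1,2,\dots,\infty\}$ and finite $D$, define *model $h$* by
$$\mu^{h,\tau}_D(\sigma)\propto x^{e_D(\sigma)}\,n^{\#^h_D(\sigma)},\qquad\sigma=\tau\text{ off }D.$$
Here $e_D$ counts disagreeing pairs of neighbours that meet $D$. The term $\#^h_D$ counts loops of diameter at most $h$ whose support meets $D$.

These kernels are consistent, and invariant under lattice symmetries and the global spin flip. For finite $h$ the interaction has range $h$. We have $e_D\le6|D|$, and $\#_D^h\le3|D|$ because a face borders at most three loops. Hence:

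**(C)** As $(n,x)\to(1,x_0)$, the kernel $\mu^{h,\tau}_D$ converges to the Ising kernel at $x_0$, uniformly in $h$, in $\tau$, and in $D$ of bounded size.

A law $\nu$ on $\{\pm\}^{\mathbb T}$ is *$h$-Gibbs in $D$* if its conditional law given $\sigma_{D^c}$ is $\mu_D^{h,\sigma}$. We omit $h$ when it is fixed. The property passes to subsets of $D$, and it survives conditioning on spins outside the subset.

If $\Lambda\supset\Lambda(D)$, then $\mathbb P^\xi_\Lambda$, lifted to spins with a fair global sign, is $\infty$-Gibbs in $D$.

Define
$$\alpha(\ell,d)=\sup\big\{\|\nu|_S-\nu'|_S\|:\ \operatorname{diam}S\le d,\ \ \nu,\nu'\text{ Gibbs in }S^{+\ell}\big\}.$$

### Quads

A *quad* $Q$ is a simple cycle of $\mathbb T$ partitioned into four nonempty consecutive arcs $a,s,b,t$. Let $\bar Q$ be the closed disc it bounds, and let $Q^\circ$ be the set of sites strictly inside.

An *$a$–$b$ crossing* is a simple path $\gamma$ in $\bar Q$ from $a$ to $b$ whose set $\gamma^\circ$ of inner sites lies in $Q^\circ$. It is a *$+$ crossing* if all its inner sites are $+$. The spins at its endpoints are irrelevant. Other crossings are defined in the same way. An $s$–$t$ crossing cuts $\bar Q$ into two discs, its *$a$-side* and its *$b$-side*.

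Let $\mathrm{Cr}(Q)$ be the event that there is a $+$ crossing from $a$ to $b$. Let $\pi_+(Q)$ and $\pi_-(Q)$ be the supremum and infimum of $\nu(\mathrm{Cr}(Q))$ over laws $\nu$ that are Gibbs in $Q^\circ$.

We use two standard planar facts (see [K]), together with their versions for the other arcs and the other sign.

**Duality.** A set $Y\subset Q^\circ$ meets every $a$–$b$ crossing if and only if some $s$–$t$ crossing has all its inner sites in $Y$.

**Exploration.** Colour each site of $Q^\circ$ either by a prescribed sign or by its spin. If there is a $-$ crossing from $s$ to $t$, then there is one, $\gamma$, *nearest to $a$*: its $a$-side is contained in that of every other. The event that $\gamma$ takes a given value depends only on the unprescribed spins of $Q^\circ$ in its closed $a$-side.

Conditioning on $\gamma$ therefore preserves the Gibbs property at all other sites. These include the interior of the $b$-side of any $s$–$t$ crossing built from sites of $\gamma$ and sites prescribed to be $-$.

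Call $Q$ an *$(r,R)$-quad with centre $z$* if $a\subset B(z,r)$ and every path in $\bar Q$ from $a$ to $b$ leaves $B(z,R)$. Put
$$\beta(r,R)=\sup\{\pi_+(Q):Q\text{ is an }(r,R)\text{-quad}\}.$$
The property we propagate is
$$\mathbf G_c(r):\qquad\beta(r,10r)\le1-c.$$

## 3. From weak mixing to crossings

In this section $n$, $x$ and $h$ are arbitrary.

**Lemma 3.** If $\rho\ge11r$, then $\beta(r,\rho)\le\beta(r,10r)\,\beta(11r,\rho)$.

*Proof.* Let $Q$ be an $(r,\rho)$-quad with centre $z$. Let $Y$ consist of the sites of $Q^\circ$ at distance $11r$ from $z$ that are joined to $a$ within $\bar Q\cap B(z,11r)$. Every $a$–$b$ crossing meets $Y$, so there is an $s$–$t$ crossing $\Gamma$ with $\Gamma^\circ\subset Y$.

If $\Gamma^\circ$ is empty, there is no $a$–$b$ crossing. Otherwise, the $a$-side of $\Gamma$ is an $(r,10r)$-quad from $a$ to $\Gamma^\circ$, and the $b$-side is an $(11r,\rho)$-quad from $\Gamma^\circ$ to $b$. Their interiors are disjoint, and on $\mathrm{Cr}(Q)$ both are crossed. ∎

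Let $N(\ell)$ be the set of sites of $Q^\circ$ within distance $\ell$ of the boundary cycle. Let $N_s$ be the set of sites of $Q^\circ$ joined to $s$ by a path of length at most $\ell$ that lies in $Q^\circ$ except for its last site. Define $N_a,N_b,N_t$ likewise. These four sets cover $N(\ell)$.

For $Z\subset Q^\circ$, let $E_Z$ be the event that some $s$–$t$ crossing has each inner site either $-$ or in $Z$. By duality, $E_\emptyset=\mathrm{Cr}(Q)^c$.

**Lemma 4.** Let $\ell\le\rho$. Suppose every path in $\bar Q$ from $a$ to $b$ has diameter greater than $4\rho$. Then, for $\nu$ Gibbs in $Q^\circ$,
$$\nu(E_{N_s\cup N_t}\setminus E_\emptyset)\le4\beta(\ell,\rho).\tag{1}$$
If the same hypothesis also holds for paths from $s$ to $t$, then
$$\pi_+(Q)-\pi_-(Q)\le8\beta(\ell,\rho)+\alpha(\ell,\operatorname{diam}Q).\tag{2}$$

*Proof.* We show that $\nu(E_{Z\cup N_s}\setminus E_Z)\le2\beta(\ell,\rho)$ for every $Z$. Applying this once for $s$ and once for $t$ gives (1).

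Prescribe the sign $-$ on $Z\cup N_s$, and work on the event $E_{Z\cup N_s}\setminus E_Z$. Take the $-$ crossing from $s$ to $t$ nearest to $a$. It has an inner site, since $E_Z$ fails, so it has a last site $z_1$ in $N_s$. Replace the part before $z_1$ by a simple path $\chi_1$ from $s$ to $z_1$ through $N_s$, of length at most $\ell$ and chosen by a fixed rule. This gives a crossing $\Gamma_1$.

Regard the $b$-side of $\Gamma_1$ as a quad $Q_1$ from $\chi_1\cap Q^\circ$ to $b$. Starting instead from the crossing nearest to $b$, define $z_2,\chi_2,\Gamma_2$, and a quad $Q_2$ from $\chi_2\cap Q^\circ$ to $a$.

Since $E_Z$ fails, there is a $+$ crossing of $\sigma$ from $a$ to $b$ that avoids $Z$. It can meet $\Gamma_i$ only in $\chi_i$. Hence both $\mathrm{Cr}(Q_1)$ and $\mathrm{Cr}(Q_2)$ occur.

We claim that some $Q_i$ is an $(\ell,\rho)$-quad with centre $z_i$. If not, there are connected subgraphs $P_i\subset\bar Q\cap B(z_i,\rho)$ containing $\chi_i$, such that $P_1$ meets $b$ and $P_2$ meets $a$. These subgraphs intersect:

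- This is clear if $\chi_1$ meets $\chi_2$.
- Otherwise $\chi_1$ misses $\Gamma_2$, because $\Gamma_2$ avoids $N_s$ after $z_2$. By extremality, $z_1$ is on the $a$-side of $\Gamma_2$, and hence so is $\chi_1$. Thus $a$, the foot of $\chi_1$, the foot of $\chi_2$, and $b$ occur in this order along the boundary. Planarity forces $P_1$ and $P_2$ to meet.

So $P_1\cup P_2$ joins $a$ to $b$ and has diameter at most $4\rho$, a contradiction.

By exploration, for each $i$ the probability that $Q_i$ is an $(\ell,\rho)$-quad and is crossed is at most $\beta(\ell,\rho)$. This proves (1).

For (2), prescribe $-$ on $N_s\cup N_t$ and $+$ on the rest of $N(\ell)$. Let $\hat E$ be the event that this colouring has a $-$ crossing from $s$ to $t$. By (1), $\nu(\hat E\setminus E_\emptyset)\le4\beta(\ell,\rho)$. By duality and (1) with signs and arcs exchanged, $\nu(E_\emptyset\setminus\hat E)\le4\beta(\ell,\rho)$. Finally, $\hat E$ depends only on the spins in $S=Q^\circ\setminus N(\ell)$, and $S^{+\ell}\subset Q^\circ$. ∎

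### Building circuits

Consider one of the annuli $A(2R,8R)$, $A(R,\lfloor3R/2\rfloor)$, $A(\lfloor3R/2\rfloor,2R)$ or $A(R,2R)$, with $R$ large. Embed $\mathbb T$ with unit edges and with one family of lattice lines vertical.

Cut the annulus along lattice paths of length $O(R)$ that lie within $O(1)$ of the rays at angles $60^\circ i\pm15^\circ$. Let $S_1,\dots,S_6$ be the sectors centred at the angles $60^\circ i$, viewed as quads from the inner boundary to the outer one.

For radial crossings $\gamma,\gamma'$ of two different sectors, let $[\gamma,\gamma']$ be the region swept counterclockwise from $\gamma$ to $\gamma'$. We view it as a quad from $\gamma^\circ$ to $\gamma'^\circ$.

**Lemma 5.** Suppose $\pi_-(S_i)\ge p$ for all $i$. Suppose also that $\pi_-([\gamma,\gamma'])\ge p$ whenever $\gamma$ crosses $S_i$ and $\gamma'$ crosses $S_{i+1}$, with indices modulo $6$. Then every law that is Gibbs in the annulus gives probability at least $p^{12}$ to the existence of a $+$ circuit.

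*Proof.* Let $\gamma_i^-$ and $\gamma_i^+$ be the first and last radial $+$ crossings of $S_i$ in counterclockwise order. For $2\le j\le6$, let $C_j$ be the event that $\gamma_1^+$ and $\gamma_j^-$ exist and $[\gamma_1^+,\gamma_j^-]$ is crossed. The event that $C_j$ holds with given values of these two paths depends only on the closed region between them.

Reveal $\gamma_1^-$, then $\gamma_2^+$, and then ask for a crossing of $[\gamma_1^-,\gamma_2^+]$. This shows that $C_2$ has probability at least $p^3$.

Given $C_j$, $\gamma_1^+$ and $\gamma_j^-$, with $j\le5$, reveal $\gamma_{j+1}^+$ and ask for a crossing of $[\gamma_j^-,\gamma_{j+1}^+]$. This succeeds with probability at least $p^2$ and implies $C_{j+1}$.

Finally, given $C_6$, $\gamma_1^+$ and $\gamma_6^-$, a crossing of $[\gamma_6^-,\gamma_1^+]$ has probability at least $p$ and closes a circuit. ∎

Call a quad *regular at scale $R$* if its diameter is at most $K_0R$ and both pairs of opposite arcs are at distance at least $R/K_0$.

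**Lemma 6.** There are absolute constants $K_0\ge16$, $c_0>0$ and $\eta\in(0,c_0/2]$ with the following property. Suppose $R\ge K_0$ and $\pi_+-\pi_-\le\eta$ for all quads regular at scale $R$. Then every law that is Gibbs in $A(2R,8R)$ gives probability at least $c_0$ to a $+$ circuit there, and likewise to a $-$ circuit.

*Proof.* We adapt Smirnov's reflection proof of RSW; see [W]. The proof has a bounded number of steps, and all dimensions are fixed multiples of $R$ up to $O(1)$. So $K_0$ can be chosen to make every quad to which we apply the hypothesis regular.

If $\mathrm{Cr}(Q)\subset\mathrm{Cr}(Q')$ and $Q'$ is regular, then a law that is Gibbs in both interiors shows that
$$\pi_-(Q')\ge\pi_-(Q)-\eta.\tag{3}$$

Our rectangles have their vertical sides $a,b$ on lattice lines. Their horizontal sides are zigzag paths, which are invariant under reflection in vertical lattice lines. Coordinates are rounded accordingly.

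*Step 1: a first rectangle.* Take a lattice rhombus whose closed vertical sides are $a,b$. Reflection in a diagonal maps $s,t$ into $a,b$. Duality and the spin flip then give $\pi_+\ge1/2$. By (3), a rectangle of the same width $w$ and of height $2w$ has $\pi_-\ge1/2-2\eta$.

*Step 2: lengthening.* Suppose a rectangle of width $w$ and height $H$ has $\pi_-\ge p$. We show that a rectangle of width $3w/2$ and height $H'=5H/4$ has $\pi_-\ge p^2/8-2\eta$.

Place the given rectangle as $[-w,0^+]\times[0,H]$, where $0^+$ is the first lattice line to the right of the vertical axis. Put $P=[-w,w]\times[0,H']$. Reveal the lowest $+$ crossing of the given rectangle. Let $\gamma$ be its initial segment up to its first visit to the axis, and let $\bar\gamma$ be the mirror image of $\gamma$.

Make the part of $P$ above $\gamma\cup\bar\gamma$ a quad $Q_\gamma$ with the following arcs:

- $a$ is $\gamma$ without its first site;
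- $s=\bar\gamma^\circ$;
- $b$ runs from the right end of $\bar\gamma$, up the right side and along the top, as far as the axis;
- $t$ is the rest.

The interior of $Q_\gamma$ is unexplored, because $\gamma$ followed by one edge of $\bar\gamma$ is itself a $+$ crossing of the given rectangle. Reflection maps $s$ into $a$ and $t$ into $b$. Hence $\pi_+(Q_\gamma)\ge1/2$ and $\pi_-(Q_\gamma)\ge1/2-\eta$.

Let $\mathcal B$ be the event that $P$ has a $+$ crossing from its left side to its right side or to the right half of its top. We have shown that $\mathcal B$ has probability at least $q=p(1/2-\eta)$ under every law that is Gibbs in $P^\circ$.

Let $P'=[-w,w/2]\times[0,H']$, and fix a law that is Gibbs in a large ball. With probability at least $q/2$, $P'$ is crossed horizontally; or else, with probability at least $q/2$, $P'$ has a $+$ crossing from its left side to the part of its top with abscissa in $[0,w/2)$.

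In the second case, reveal the crossing $\gamma'$ of this kind nearest to the top left corner. Consider the part of $[-w,3w/4]\times[0,H']$ below $\gamma'$. Make it a quad in which $b$ is the right side, and $a$ consists of $\gamma'$ without its last site together with the left side below $\gamma'$.

The mirror image of $\mathcal B$ in the line of abscissa $-w/8$ implies that this quad is crossed. So the quad has $\pi_-\ge q-\eta$. A crossing of it, together with $\gamma'$, crosses $P'$ horizontally.

In both cases $\pi_-(P')\ge q(q-\eta)/2-\eta\ge p^2/8-2\eta$.

*Step 3: circuits.* Step 2 multiplies the aspect ratio by $6/5$. Choose the initial width suitably and iterate a fixed number of times. For small $\eta$, this gives a rectangle of width at least $11R$ and height at most $R/3$ with $\pi_-\ge2p_*$, where $p_*>0$ is absolute.

A crossing of a suitable translate crosses $[R,8R]\times[-R/4,R/4]$, and hence crosses $S_6$ radially. A crossing of another translate crosses $[-5R,5R]\times[3R,4R]$, and hence crosses every $[\gamma,\gamma']$ with $\gamma$ in $S_1$ and $\gamma'$ in $S_2$.

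By rotation and (3), Lemma 5 applies with $p=p_*$ once $\eta\le p_*$. Take $c_0=p_*^{12}$ and decrease $\eta$ if necessary. ∎

### The next scale

Let $Q$ be an $(R,10R)$-quad with centre $0$. For $0\le u\le R$, let $V(u)$ be the set of sites $v\in\bar Q$ with $|v|>2R-u$ that are joined to $a$ within $\bar Q\cap B_{8R+u}$. Then:

- **(V1)** $V(u)$ is disjoint from $a\cup b$.
- **(V2)** If $u+d\le R$, a path in $\bar Q$ that starts at $v\in V(u)$ and stays in $B(v,d)$ lies in $V(u+d)$.

Let $E(\ell,u)$ be the event that some $s$–$t$ crossing has all its inner sites in $V(u)$, each being either $-$ or in $N(\ell)$.

- **(V3)** A $-$ circuit in $A(2R,8R)$ implies $E(\ell,0)$. The event $E(\ell,0)$ depends only on a set $S\subset B_{8R}$ with $S^{+\ell}\subset Q^\circ$.

Indeed, every $a$–$b$ crossing first meets the circuit at a site of $V(0)$, so duality gives the first claim. For the second, take $S=(V(0)\cap Q^\circ)\setminus N(\ell)$.

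**Proposition 7.** For each $c\in(0,c_0/2]$ there are an integer $K\ge16$ and $\delta\in(0,c_0/2]$, depending only on $c$, with the following property. Suppose that $R\ge K$, that $\mathbf G_c(r)$ holds for all $r<R$, and that
$$\alpha(\lfloor R/K\rfloor,KR)\le\delta.\tag{4}$$
Then $\mathbf G_c(R)$ holds, and so does the conclusion of Lemma 6.

*Proof.* Choose $j$ with $8(1-c)^j\le\eta/2$. Set $\delta=\eta/2$, $K=5\cdot11^j\lceil K_0\rceil$, $\ell=\lfloor R/K\rfloor$ and $\rho=11^j\ell$. Then $4\rho<R/K_0$, and Lemma 3 gives $8\beta(\ell,\rho)\le\eta/2$. By (2), Lemma 6 applies.

Let $Q$ be an $(R,10R)$-quad with centre $0$, and let $\nu$ be Gibbs in $Q^\circ$. Compare $\nu$ with a law that is Gibbs in $B_{10R}$. By (V3) and (4), $\nu(E(\ell,0))\ge c_0-\delta$.

By (V1) and (V2), a shortest path from a site of $V(0)\cap N(\ell)$ to the boundary ends on $s\cup t$. Hence $E(\ell,0)\subset E_{N_s\cup N_t}$. Now (1) gives
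$$\nu(\mathrm{Cr}(Q)^c)\ge c_0-\delta-4\beta(\ell,\rho)\ge c_0/2\ge c.\qquad∎$$

## 4. Large loops are a small perturbation

**Lemma 8.** For $c>0$ and $L\ge1$ there is $C_1=C_1(c,L)$ with the following property. Let $100\le\ell\le h\le\infty$, with $\ell$ finite, and suppose model $h$ satisfies $\mathbf G_c(\lfloor\ell/100\rfloor)$. Let $\operatorname{diam}U\le L\ell$, and let $\nu$ be $h$-Gibbs in $U^{+\ell}$. Let $\mathcal N$ count the loops of diameter greater than $\ell$ whose support meets $U$.

Then $\mathbb E_\nu\mathcal N\le C_1$. Moreover, there is a law $\tilde\nu$ that is $\ell$-Gibbs in $U$ and satisfies
$$\|\nu-\tilde\nu\|\le C_1|\log n|.$$

*Proof.* Put $r=\lfloor\ell/100\rfloor$. For an $(r,10r)$-quad $Q$ inside $U^{+\ell}$, let $M_Q$ be the maximal number of $+$ crossings from $a$ to $b$ with disjoint sets of inner sites.

Reveal the $+$ crossing nearest to $s$. Its $t$-side is again an $(r,10r)$-quad, and it contains at least $M_Q-1$ such crossings. By induction, $\nu(M_Q\ge j)\le(1-c)^j$.

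Tile the plane by lattice rhombi of side $12r$. Around each cell meeting $U^{+1}$, take the $3\times3$ block of cells. It has diameter at most $72r<\ell-1$ and lies in $U^{+\ell}$. A path from the central cell to the boundary of the block crosses one of four $12r\times36r$ parallelograms in the short direction.

Split the starting side of each parallelogram into at most $37$ arcs of diameter at most $r$. Each arc, with the opposite side, defines an $(r,10r)$-quad. Altogether we obtain $J\le CL^2$ quads, where $C$ is absolute.

For a loop counted by $\mathcal N$, the $+$ sites of its support form a connected set of diameter at least $\ell-1$ that meets $U^{+1}$. This set therefore crosses one of the $J$ quads. Each site belongs to at most three supports, so Menger's theorem gives $\mathcal N\le3\sum_QM_Q$. By convexity, there is $u=u(c,L)>0$ such that
$$\mathbb E_\nu e^{u\mathcal N}\le\max_Q\mathbb E_\nu e^{3JuM_Q}\le2.$$
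In particular, $\mathbb E_\nu\mathcal N\le1/u$.

Obtain $\tilde\nu$ from $\nu$ by resampling $U$ according to model $\ell$. Put $\varepsilon=|\log n|$. Then $d\tilde\nu/d\nu=f/g$, where $|\log f|\le\varepsilon\mathcal N$ and $g=\mathbb E_\nu[f\mid\sigma_{U^c}]$. We have
$$(1-f/g)^+\le(\log g-\log f)^+\le(g-1)^++\varepsilon\mathcal N.$$
For $\varepsilon\le u$, convexity now gives
$$\|\nu-\tilde\nu\|\le2\,\mathbb E_\nu[e^{\varepsilon\mathcal N}-1]\le2\varepsilon/u.$$
For $\varepsilon>u$ the bound $2\varepsilon/u$ is trivial. Take $C_1=2/u$. ∎

## 5. A mixing coefficient that contracts

In this section we work in model $h=\ell<\infty$.

Let $A,F\subset U$ be finite. Let $\kappa$ be a kernel that assigns a law on $\{\pm\}^A$ to each configuration on $F$. For a set $W$ with $W\cap U=F$, put
$$\Phi(\nu;W,\kappa)=\mathbb E_\nu\big\|\nu(\sigma_A\in\cdot\mid\sigma_W)-\kappa(\sigma_F)\big\|.$$
This quantity has two elementary properties.

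- **(Φ1)** It is increasing in $W$, by convexity of the norm.
- **(Φ2)** It is $2$-Lipschitz in $\nu$. Indeed, it is the distance between the laws of $(\sigma_W,\sigma_A)$ and $(\sigma_W,Y)$, where $Y$ is sampled from $\kappa(\sigma_F)$.

Define
$$\Theta(A,U)=\max_{F\subset U}\ \min_\kappa\ \max_{\nu\text{ Gibbs in }U}\Phi(\nu;F\cup U^c,\kappa),\qquad\theta(\ell)=\Theta(B_\ell,B_{3\ell}).$$
Thus $\theta(\ell)$ always refers to model $\ell$. The spins outside $U$ are arbitrary, but those on $F$ are averaged. This averaging makes $\Theta$ stable under the perturbation in Lemma 8.

The conditional law in the definition of $\Theta$ is $\mu^{\ell,\sigma}_{U\setminus F}|_A$. So $\Phi(\nu;F\cup U^c,\kappa)$ is convex in $\kappa$, and affine in the law of the finitely many relevant spins outside $U$. By the minimax theorem, $\min_\kappa$ and $\max_\nu$ may be exchanged.

By (Φ1) and projection, $\Theta(A,U)$ is increasing in $A$ and decreasing in $U$. It is also subadditive:
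$$\Theta(A_1\cup A_2,U)\le\Theta(A_1,U)+\Theta(A_2,U).$$
To see this, assume $A_1$ and $A_2$ are disjoint. Sample $A_1$ with the optimal kernel for $F$, and then sample $A_2$ with the optimal kernel for $F\cup A_1$. Then apply the inequality $\|p_1\otimes p_2-\kappa_1\otimes\kappa_2\|\le\|p_1-\kappa_1\|+\mathbb E_{p_1}\|p_2-\kappa_2\|$.

Covering a set $S$ by balls of radius $\ell$ centred in $S$, we obtain an absolute constant $C_0\ge1$ such that
$$\Theta(S,S^{+3\ell})\le C_0L^2\,\theta(\ell)\qquad\text{if }\operatorname{diam}S\le L\ell,\ L\ge1.\tag{5}$$
Taking $F=\emptyset$ shows that
$$\|\nu|_A-\nu'|_A\|\le2\Theta(A,U)\qquad\text{for }\nu,\nu'\text{ Gibbs in }U.\tag{6}$$

**Proposition 9.** There are an absolute integer $m$ and an absolute $\theta_*>0$ such that $\theta(\ell)\le\theta_*$ implies
$$\Theta(B_{10m\ell},B_{20m\ell})\le\theta(\ell)/2.$$

*Proof.* Put $A=B_{10m\ell}$ and $U=B_{20m\ell}$. Fix $F\subset U$ and a law $\nu$ that is Gibbs in $U$. By minimax, it suffices to bound $\Phi(\nu;F\cup U^c,\kappa)$ for the kernel $\kappa(\sigma_F)=\nu(\sigma_A\in\cdot\mid\sigma_F)$.

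*Layers.* For $1\le j\le m$, set
$$\rho_j=(20m-10j)\ell,\qquad Z_j=B_{\rho_j+\ell}\setminus B_{\rho_j},\qquad U_j=Z_j^{+3\ell}.$$
The sets $U_j$ lie in $U$ and are at mutual distance greater than $\ell$. By (5),
$$\Theta(Z_j,U_j)\le\vartheta:=C_0(40m)^2\theta(\ell).$$
Once $m$ is fixed, we choose $\theta_*$ so that $m\vartheta\le1$.

Let $\kappa_j$ be an optimal kernel for $(Z_j,U_j,F\cap U_j)$, and put
$$f_j=\big\|\mu^{\ell,\sigma}_{U_j\setminus F}|_{Z_j}-\kappa_j(\sigma_{F\cap U_j})\big\|.$$
Given the spins outside $\bigcup_jU_j$, the variables $f_j\in[0,1]$ are independent and have means at most $\vartheta$. Expanding over the $15$ partitions of four indices gives
$$\mathbb E_\nu\Big(\sum_jf_j\Big)^4\le15m\vartheta.$$

Let $W_j=F\cup U^c\cup Z_1\cup\dots\cup Z_{j-1}$, and put
$$e_j=\big\|\nu(\sigma_{Z_j}\in\cdot\mid\sigma_{W_j})-\kappa_j(\sigma_{F\cap U_j})\big\|.$$
Since $W_j\cap U_j=F\cap U_j$, convexity gives $e_j\le\mathbb E_\nu[f_j\mid\sigma_{W_j}]$. For any $g\ge0$,
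$$\mathbb E_\nu\Big[g\sum_je_j\Big]\le\mathbb E_\nu\Big[\max_j\mathbb E_\nu[g\mid\sigma_{W_j}]\sum_jf_j\Big].$$
Hölder's inequality and Doob's maximal inequality in $L^{4/3}$ therefore give
$$\Big\|\sum_je_j\Big\|_{L^4}\le4(15m\vartheta)^{1/4}.\tag{7}$$

*Coupling.* We construct two samples $\sigma,\sigma'$ of $\nu$. First sample $\sigma_F=\sigma'_F$. Given this, sample $\sigma_{U^c}$ and $\sigma'_{U^c}$ independently. Then sample $Z_1,\dots,Z_m$ in order, each time coupling the two conditional laws maximally.

Let $I_j$ be the indicator that the samples differ on $Z_j$. If $I_j=0$, the conditional laws on $B_{\rho_j}$ coincide, because the interaction has range $\ell$. The samples then agree on all later layers, and can be made to agree on $A=B_{\rho_m}$. Writing $\mathcal D=\{I_1=\dots=I_m=1\}$, convexity gives
$$\Phi(\nu;F\cup U^c,\kappa)\le\mathbb E\big\|\mu^{\ell,\sigma}_{U\setminus F}|_A-\mu^{\ell,\sigma'}_{U\setminus F}|_A\big\|\le\mathbb P(\mathcal D).$$

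Given the past, $I_j=1$ has probability at most $d_j=e_j(\sigma)+e_j(\sigma')$. With the convention $0/0=0$, successive conditioning gives
$$\mathbb E\Big[I_1\prod_{j=2}^m\frac{I_j}{d_j}\Big]\le\mathbb EI_1\le2\vartheta.$$
If $\sum_jd_j\le(m-1)/2$, the arithmetic–geometric mean inequality gives $\prod_{j\ge2}d_j\le2^{1-m}$. We bound the complementary event by (7) and Markov's inequality. Thus
$$\mathbb P(\mathcal D)\le2^{2-m}\vartheta+\Big(\frac{16}{m-1}\Big)^4\,15m\vartheta\le\frac{C\,\theta(\ell)}m,$$
with $C$ absolute. Choose $m\ge\max(2,2C)$. ∎

## 6. The starting point: the Ising model

In this section $n=1$ and $x=x_0\in(1/\sqrt3,1]$. All the models $h$ coincide with the ferromagnetic Ising model on $\mathbb T$ above its critical temperature. We use its monotonicity in boundary conditions and three published facts.

- With $+$ boundary conditions on $B_d$, the magnetisation at $0$ decays exponentially in $d$ [ABF, DRT]. In particular, there is a unique infinite-volume measure $\mu$.
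- On a finite graph with arbitrary, possibly infinite, external fields, the difference between the magnetisations at a site under $+$ and $-$ boundary conditions is at most its value at zero field [DSS, Theorem 1.1].
- Uniqueness implies that, with $-$ boundary conditions on $B_{2k}$, a $+$ circuit in $B_{2k}$ surrounds $B_k$ with probability at least some $c_1>0$ independent of $k$ [DGPS, Theorem 5, P2 ⇒ P5].

In this section the constants $C,\lambda>0$ depend only on $x_0$. Treat the spins on $F$ as infinite fields. The first two facts and the monotone coupling then give
$$\Theta(S,S^{+d})\le C|S|e^{-\lambda d}.\tag{8}$$
The third fact, applied in successive annuli with the signs reversed, gives
$$\mu\big(-\text{ circuit in }A(2R,8R)\big)\ge c_1,\qquad\mu\big(+\text{ path across }A(r,R)\big)\le C(r/R)^\lambda.\tag{9}$$

We need a localised crossing estimate in rough quads. Strong RSW estimates for this model have been announced in [F]; we prove the version we use.

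**Proposition 10.** There is $c_2=c_2(x_0)>0$ with the following property. For every $R$, every $(R,10R)$-quad with centre $0$, and every $\nu$ Gibbs in $Q^\circ$, with probability at least $c_2$ there is a $-$ crossing from $s$ to $t$ whose inner sites lie in $B_{10R}$.

*Proof.* For bounded $R$, require all spins of $Q^\circ\cap B_{10R}$ to be $-$ and use duality.

For large $R$ we use the events $E(\ell,u)$ of Section 3. We claim that, for large even $\ell$ with $u+2\ell^2\le R$,
$$\nu\big(\text{a }-\text{ crossing from }s\text{ to }t\text{ with inner sites in }V(R)\big)\ge e^{-C\ell}\,\nu(E(\ell,u)),\tag{10}$$
$$\nu\big(E(\ell,u)\setminus E(\ell/2,u+2\ell^2)\big)\le C\ell^{-2\lambda/5}.\tag{11}$$

*An almost complete crossing.* From each site of $V(u)\cap N(\ell)$, fix a shortest path to the boundary. By (V1) and (V2), it ends on $s\cup t$. Let $Y\subset N(\ell)\cap V(u+\ell)$ be the set of sites of $Q^\circ$ on these paths.

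Give each $y\in Y$ a *connector*: a path through $Y$, of length at most $\ell$, from $y$ to $s\cup t$. Label $y$ by the arc its connector reaches. Sites of $s$ and $t$ carry their own label and a trivial connector.

Prescribe $-$ on $Y$, keep the spins on $V(u)\setminus N(\ell)$, and prescribe $+$ elsewhere in $Q^\circ$. On $E(\ell,u)$ this colouring has a $-$ crossing from $s$ to $t$. Condition on the one, $\gamma$, nearest to $a$.

Among the labelled sites along $\gamma$, choose two consecutive ones $z_1,z_2$ with labels $s$ and $t$. Join the part of $\gamma$ between them to their connectors, and erase loops. This gives an $s$–$t$ crossing $\Gamma$ with $\Gamma^\circ\subset V(u+\ell)$. All its inner sites have spin $-$, except possibly those in
$$X=\Gamma\cap Y\subset B(z_1,\ell)\cup B(z_2,\ell),\qquad|X|\le2\ell.$$

Let $O$ be the interior of the $b$-side of $\Gamma$. The conditional law is Gibbs in $X\cup O$. Requiring all spins of $X$ to be $-$ proves (10).

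*Proof of (11).* Put $u'=u+2\ell^2$, and suppose that $E(\ell/2,u')$ fails. By duality, there is an $a$–$b$ crossing whose sites in $V(u')$ are all $+$ and outside $N(\ell/2)$. Its last site $y$ on $\Gamma$ lies in $X$.

By (V1) and (V2), this crossing continues from $y$ through $+$ sites of $O\setminus N(\ell/2)$ up to distance $\ell^2$ from $y$. So, for some $i$, it crosses both annuli around $z_i$ with radii $(3\ell,\ell^{7/5})$ and $(\ell^{3/2},\ell^{19/10})$.

For large $\ell$ and each $i$, one of these two annuli is at distance greater than $\ell$ from $X$. Choose it as a function of $\gamma$, and let $S$ be its intersection with $O\setminus N(\ell/2)$. Then $|S|\le C\ell^4$ and $S^{+\ell/2}\subset Q^\circ\setminus X$.

The spins on $\Gamma^\circ\setminus X$ are $-$. Hence the conditional law on $O$ is stochastically dominated by the restriction to $O$ of the Ising measure on $Q^\circ\setminus X$ with $+$ boundary conditions. By (6), (8) and (9), the probability of a $+$ path in $S$ across the chosen annulus is at most
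$$C\ell^{-2\lambda/5}+C\ell^4e^{-\lambda\ell/2}.$$
Summing over $i=1,2$ proves (11).

*Conclusion.* Fix a power of two $\ell_*$ so large that (10) and (11) hold for $\ell\ge\ell_*$, and the bounds in (11), summed over powers of two above $\ell_*$, total at most $c_1/4$.

Let $\ell'$ be the largest power of two not exceeding $R^{1/3}$. For large $R$, (V3), (6), (8) and (9) give $\nu(E(\ell',0))\ge c_1/2$.

Apply (11) with $\ell=\ell',\ell'/2,\dots,2\ell_*$. We obtain $\nu(E(\ell_*,u))\ge c_1/4$ for some $u\le3R^{2/3}$. Now (10) finishes the proof. ∎

## 7. The joint induction

**Proposition 11.** Let $x_0\in(1/\sqrt3,1]$, let $c=\min(c_0,c_2)/2$, and let $K,\delta$ be given by Proposition 7. For all $(n,x)$ in an open neighbourhood of $(1,x_0)$, model $\infty$ satisfies $\mathbf G_c(R)$ for all $R$, and satisfies (4) for all large $R$.

*Proof.* Let $m,\theta_*$ be given by Proposition 9, and set
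$$L=50K^2m,\qquad\delta_1=\min\Big(\theta_*,\frac{\delta}{4C_0L^2}\Big).$$
By (8), we can choose $\ell_0\ge100$ such that $\theta(\ell_0)\le\delta_1/2$ at $(1,x_0)$. Put $\ell_k=(10m)^k\ell_0$. We prove the following two statements for all $k\ge0$.

- $(\mathrm M_k)$: $\theta(\ell_k)\le\delta_1$.
- $(\mathrm R_k)$: every model $h\in[\ell_k,\infty]$ satisfies $\mathbf G_c(R)$ for all $R\le4K\ell_k$.

*The initial scale.* Near $(1,x_0)$, the statement $(\mathrm M_0)$ follows from (C) and (Φ2).

For $(\mathrm R_0)$, apply Proposition 10 and (C) on the set $Q^\circ\cap B_{10R}$ as follows. If all its spins are $-$, then $Q$ is not crossed, but we need the constant $c$ to be independent of $\ell_0$. So condition on all spins outside $D=Q^\circ\cap B_{10R}$, and consider the event in Proposition 10, which depends only on $\sigma_D$.

The proof of that proposition applies, with the same constant, to any law that is Gibbs in $D$. Indeed, every set $S^{+\ell}$ and every set $X$ used there lies in $B_{10R}$. In the domination step, one replaces $O$ by $O\cap D$ and $Q^\circ\setminus X$ by $D\setminus X$.

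Thus the event has probability at least $c_2$ under every Ising kernel on $D$. For $R\le4K\ell_0$ the size of $D$ is bounded. By (C), the event has probability at least $c_2/2$ near $(1,x_0)$, uniformly in $Q$, $h$ and the boundary condition. This proves $(\mathrm R_0)$.

Shrink the neighbourhood so that also
$$C_1(c,L)\,|\log n|\le\delta_1/4.\tag{12}$$
The neighbourhood is now fixed. Assume $(\mathrm M_k)$ and $(\mathrm R_k)$.

*Crossings at the next scale.* Let $h\ge\ell_k$ and $\operatorname{diam}S\le4K^2\ell_{k+1}$. Let $\nu,\nu'$ be $h$-Gibbs in $S^{+4\ell_k}$. The set $U=S^{+3\ell_k}$ has diameter at most $L\ell_k$.

By Lemma 8 and (12), each of $\nu,\nu'$ is within $\delta_1/4$ of a law that is $\ell_k$-Gibbs in $U$. By (5) and (6), model $h$ therefore satisfies
$$\alpha(4\ell_k,4K^2\ell_{k+1})\le2C_0L^2\delta_1+\delta_1/2\le\delta.$$
This gives (4) for $4K\ell_k<R\le4K\ell_{k+1}$. Applying Proposition 7 to these values of $R$ in increasing order proves $(\mathrm R_{k+1})$.

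*Mixing at the next scale.* Put $A=B_{\ell_{k+1}}$, $U=B_{2\ell_{k+1}}$ and $U'=B_{3\ell_{k+1}}$. Fix $F\subset U'$, and let $\kappa$ be an optimal kernel for $(A,U,F\cap U)$ in model $\ell_k$.

Let $\nu$ be $\ell_{k+1}$-Gibbs in $U'$. By Lemma 8 and (12), it is within $\delta_1/4$ of a law $\tilde\nu$ that is $\ell_k$-Gibbs in $U$. By (Φ1), (Φ2) and Proposition 9,
$$\Phi(\nu;F\cup U'^c,\kappa)\le\Phi(\nu;F\cup U^c,\kappa)\le\Phi(\tilde\nu;F\cup U^c,\kappa)+\frac{\delta_1}2\le\delta_1.$$
This proves $(\mathrm M_{k+1})$. ∎

## 8. Proofs of the theorems

Let $\mathcal U$ be the union of the neighbourhoods in Proposition 11. Fix $(n,x)\in\mathcal U$ and work in model $\infty$.

**Proof of Theorem 2.** Number the pieces $a_1,\dots,a_J$ of $a$, starting next to $s$. Let $\mathcal E_j$ be the event that there is no $+$ crossing from $a_1\cup\dots\cup a_j$ to $b$. By $\mathbf G_c(r)$, the event $\mathcal E_1$ has probability at least $c$.

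By duality, $\mathcal E_j$ says that there is a $-$ crossing from $s$ to $t\cup a_{j+1}\cup\dots\cup a_J$. Condition on the one nearest to $a_1\cup\dots\cup a_j$. Any $+$ crossing from $a_{j+1}$ to $b$ must lie on its $b$-side.

If that side contains no site of $a_{j+1}$, then $\mathcal E_{j+1}$ holds. Otherwise, that side is an unexplored $(r,10r)$-quad from its part of $a_{j+1}$ to $b$. In both cases $\mathcal E_{j+1}$ has conditional probability at least $c$.

So $\mathcal E_J$ has probability at least $c^J$. Duality and the spin flip finish the proof. ∎

**Proof of Theorem 1(a).** Consider the annuli $A(R,\lfloor3R/2\rfloor)$, $A(\lfloor3R/2\rfloor,2R)$ and $A(R,2R)$. Apply Theorem 2 with $r=\lfloor R/100\rfloor$ and bounded $J$. For a sector $S_i$, subdivide one of its radial sides. For a quad $[\gamma,\gamma']$, subdivide its side on the inner boundary of the annulus. This verifies the hypotheses of Lemma 5 with some $p>0$ independent of $R$.

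With probability at least $p^{24}$, there is a $+$ circuit in the first annulus and a $-$ circuit in the second. A loop surrounding $0$ then lies between them. This gives the lower bound.

With probability at least $p$, there is a radial $+$ crossing of $A(R,2R)$. Such a crossing excludes every loop that surrounds $0$ and has its support in this annulus. This gives the upper bound.

**Proof of Theorem 1(b).** Consider the scales $R_j=10^j$ with $\max(r+1,4K\ell_0)<R_j\le R/9$. Reveal the spins in the annuli $A(2R_j,8R_j)$ from the outside in, each time coupling the two conditional laws maximally.

At scale $R_j$, both conditional laws are Gibbs in $B_{9R_j}$. By (4) and Proposition 7, with probability at least $c_0-\delta\ge c_0/2$ the two samples agree on the annulus and contain a $+$ circuit there.

No domain wall crosses such a circuit. Hence the conditional law in $B_{2R_j}$ depends only on the spins in the annulus, and the two samples can be made equal in $B_{2R_j}$. There are at least $\log_{10}(R/r)-O(1)$ attempts, which proves (b).

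**Proof of Theorem 1(c).** By (b), the measures $\mathbb P^\xi_\Lambda$ converge, as $\Lambda$ exhausts $\mathbb H$, to a limit $\mathbb P$ that does not depend on the boundary conditions. Every Gibbs measure is a mixture of the measures $\mathbb P^\xi_\Lambda$, so it must equal $\mathbb P$.

Apply (a) successively in disjoint annuli and pass to the limit. This shows that $\mathbb P$-almost surely every ball is surrounded by a loop. So there are infinitely many loops around each face, and there is no infinite path.

The kernels $\xi\mapsto\mathbb P_\Lambda^\xi$ are continuous at every configuration without infinite paths. The Gibbs equations therefore pass to the limit, and $\mathbb P$ is a Gibbs measure.

The lower bound $c\log R$ follows from (a). For the upper bound, a loop that surrounds $0$ and has diameter in $(\ell,2\ell]$ has support meeting $B_{2\ell}$. By Lemma 8, the expected number of such loops is bounded uniformly in $\ell\ge100$. Only boundedly many loops of diameter at most $100$ can surround $0$. Summing over the scales $\ell=100\cdot2^j\le2R$ gives the bound $C\log R$. ∎
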